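\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\title{Symmetric differentials and the Liouville property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\X{\widetilde{X}}
\def\B{\mathcal{B}}
\def\M{\mathcal{M}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

A complex manifold has the Liouville property if all bounded holomorphic
functions on it are constant. When does this hold for the universal cover
of a smooth complex projective variety $X$? The classical answers are
conditions on the fundamental group, such as being nilpotent or polycyclic
\cite{LZ}. One would like a criterion in terms of the algebraic geometry
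of $X$. The absence of holomorphic 1-forms is enough for a curve, but not
in general, since a compact ball quotient can have none. So we ask whether
it is enough that $X$ has no symmetric differentials, that is, no nonzero
sections of $S^i\Omega^1_X$ with $i>0$. Poincar\'e series, the usual way
to descend from a covering, do not help here. For an irreducible quotient
of the bidisc, the translates of $dz_1$ do not even tend to zero.

We answer this question, and we show that $n$ independent bounded functions
force the ring of symmetric differentials to have maximal growth.

\begin{theorem}
\label{main}
Let $X$ be a smooth complex projective variety of dimension $n>0$, with
universal cover $\X$.

(a) If $X$ has no nonzero symmetric differential, then every bounded
holomorphic function on $\X$ is constant.

(b) If $\X$ has $n$ bounded holomorphic functions whose differentials are
linearly independent at one point, then the cotangent bundle of $X$ is big.
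\end{theorem}

The functions need not be equivariant in any sense, and there is no
hypothesis on the curvature or the fundamental group of $X$. Theorem
\ref{dichotomy} is a more precise form of (a).

\begin{remark}
(1) Bounded functions are known to give positivity of the {\it canonical}
bundle; see Kikuta \cite{Kikuta}. Boucksom and Diverio showed that a compact
K\"ahler manifold is projective and of general type if its universal cover
has a bounded plurisubharmonic function which is strictly plurisubharmonic
at one point \cite[Theorem B]{BD}. (So (b) also holds for compact K\"ahler
manifolds.) An orbifold version is in \cite{CDG}. These results do not give
symmetric differentials, which many varieties of general type lack.

Kratz proved that a compact quotient of a bounded domain has nef cotangent
bundle \cite{Kratz}. Brunebarbe, Klingler and Totaro proved bigness for
subvarieties of compact quotients of bounded {\it symmetric} domains, using
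the curvature of the Bergman metric \cite[Theorem 1.1, Corollary 2.1]{BKT}.
No such curvature information is available in our situation.

(2) It is also shown in \cite{BKT} that a linear representation of $\pi_1X$
with infinite image forces a symmetric differential, a partial answer to a
question of Esnault. We use that theorem for one of the two cases in the
proof of (a). In the other case no representation appears. Part (a) shows
that a variety with infinite fundamental group and no symmetric
differentials would have a Liouville universal cover.

(3) The main step is to show that the Carath\'eodory metric has nonzero
Monge--Amp\`ere mass. If not, there is an invariant probability measure on
holomorphic discs along which the metric is flat. For a smooth metric these
would be the leaves of a Monge--Amp\`ere foliation \cite{BK}. The extremal
function of one leaf restricts to a nearby leaf as a small function in the
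Hardy space, and such a function is nearly constant far from its center. So
a leaf can be perturbed almost independently at any number of distant
points. An entropy count shows that there are too few leaves for that. The
Carath\'eodory metric need not be differentiable, and sections
\ref{graphsect} and \ref{nearsect} deal with this difficulty.

Mok used extremal bounded functions along the null directions of the
Carath\'eodory metric in his work on locally symmetric varieties \cite{Mok}.
That curves whose genus is bounded by a multiple of their degree converge to
laminar objects is an idea of de Th\'elin and Dinh \cite{deThelin, Dinh}.
The use of the graph of a subdifferential comes from Minty and Fu
\cite{Minty, Fu}. The entropy count is an induction on scales of
Loomis--Whitney type, as in \cite{Guth}.

(4) If bounded functions give local coordinates at every point of $\X$,
then $\Omega^1_X$ is both nef and big, by Theorem \ref{bundle}. For a surface
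this gives $c_1^2>c_2$. The inequality is sharp, as $c_1^2/c_2$ tends to 1
for hypersurfaces of large degree in a compact quotient of the 3-ball.
Boundedness cannot be weakened to linear growth in (b). A smooth ample
surface in an abelian threefold has nef cotangent bundle and $c_1^2=c_2$,
so that its cotangent bundle is not big.
\end{remark}

Convention: Varieties and manifolds are connected. We write $\Delta$ for the
unit disc, and $\|h\|^2=\sum |a_k|^2$ for the squared Hardy norm of
$h=\sum a_kt^k$. Discs in $X$ are lifted to a covering without change of
notation, and nearby discs are given nearby lifts. A real subspace $N$ of a
complex vector space is {\it totally real} if $N\cap iN=0$.

\section{Bundles generated by bounded functions}
\label{bundlesect}

Let $X$ be a smooth projective variety of dimension $n>0$, and let
$\X\to X$ be a Galois covering. Let $\B$ be a set of holomorphic functions
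$\X\to\overline{\Delta}$ which is convex, compact for locally uniform
convergence, and stable under deck transformations and under composition
with $\Aut(\Delta)$. The differentials $df$ for $f\in\B$ generate a coherent
subsheaf of $\Omega^1_{\X}$. It descends to a subsheaf $E\subset\Omega^1_X$.

\begin{theorem}
\label{bundle}
If $E$ is locally free of rank $n$, then $E$ is nef and big.
\end{theorem}

These terms refer to the class $\xi$ of $O(1)$ on the bundle $\P(E)$ of
lines in $E^*$ \cite[Chapter 6]{Lazarsfeld}.

Theorem \ref{main}(b) follows. Take $\B$ to be the set of all holomorphic
functions from the universal cover to $\overline{\Delta}$. There is a
birational morphism from a smooth projective variety to $X$ such that the
pullback of $E$ modulo torsion is locally free. Passing to that variety does
not change the fundamental group, the bounded holomorphic functions on the
universal cover, or the symmetric differentials. So we can assume that $E$
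is locally free. Since $S^iE\subset S^i\Omega^1_X$, bigness of $E$ implies
bigness of $\Omega^1_X$.

We start on the proof of Theorem \ref{bundle}. For the moment, $E$ may be
locally free of any rank. The coefficients of $df$ in a local frame of $E$
depend continuously on $f\in\B$, by Cramer's rule and the maximum principle.
Therefore
$$F(v)=\max_{f\in\B}|df(v)|=\max_{f\in\B}\Re df(v)$$
is a continuous norm on $E^*$, and $\log F$ is plurisubharmonic. We say that
$f$ is {\it extremal} at $v$ if $df(v)=F(v)$. A {\it flat disc} is a
holomorphic map $v:\Delta\to E^*$ such that $F\circ v$ is a positive constant.
Its projection to $X$ will always be called $x$.

\begin{lemma}
\label{hardy}
For a flat disc $v$ and any $f\in\B$,
$$\|f\circ x\|^2\leq 1-\frac{\Re df(v(0))}{F(v(0))}.$$
If $f$ is extremal at one point of the disc, then it is extremal at every
point, and $f\circ x=0$.
\end{lemma}

\begin{proof}
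Composing $f$ with automorphisms of $\Delta$ shows that
$|df(v)|\leq (1-|f|^2)F(v)$. So $|f\circ x|^2$ is at most the harmonic
function $1-\Re df(v(t))/F(v(0))$. Apply the mean value property and the
minimum principle.
\end{proof}

Now let $E$ have rank $n$, and let $U\subset X$ be the Zariski open set where
$E=\Omega^1_X$. The curvature of $F$ is a closed positive current $\omega$ on
$\P(E)$ in the class $\xi$, with continuous local potentials. So $\xi$ is nef.
From here to the end of section \ref{entropysect}, we assume that $\xi$ is not
big, which means that $\xi^{2n-1}=0$, and look for a contradiction. If $n=1$,
then $\omega=0$, every small disc in $U$ is the projection of a flat disc,
and Lemma \ref{hardy} makes an extremal function constant, which is absurd.
So $n\geq 2$.

Let $A$ denote a very ample class on $X$, a K\"ahler form in that class, and
their pullbacks. Since $\xi^{n-1}A^n>0$, there is a largest $k<n$ with
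$\xi^{2n-1-k}A^k=0$. Let $X'\subset X$ be the intersection of $k$ general
members of $|A|$. Put $Y=\P(E|_{X'})$ and $d=\dim Y\geq 2$. On $Y$ we have
\begin{equation}
\label{numbers}
\xi^d=0,\qquad \xi^{d-1}A>0.
\end{equation}
Let $M$ be the complement of the zero section in $E^*|_{X'}$. It has
dimension $m=d+1$.

\section{Random flat discs}

\begin{theorem}
\label{discs}
There is an $\Aut(\Delta)$-invariant probability measure on the flat discs
$v:\Delta\to M$ with $1\leq F\circ v\leq 2$ such that $x(0)\in U$ and
$x'(0)\neq 0$ almost surely, and the law of $v(0)$ is absolutely continuous
with respect to $\mu=(dd^cF)^{m-1}\wedge A$.
\end{theorem}

Products of currents are taken in the sense of Bedford and Taylor \cite{BT}.
They are continuous under uniform convergence of potentials and give no mass
to proper analytic subsets. We often use the following consequence of
Fubini's theorem. For an invariant measure on discs, an invariantly defined
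property holds almost surely at $t=0$ if and only if it almost surely holds
at almost every $t\in\Delta$.

\begin{proof}
By the Ohsawa--Takegoshi theorem, there are an ample hermitian line bundle
$B$ on $Y$ and a constant $c>0$ with the following property
\cite[Chapters 13 and 14]{Demailly}. For all $q\geq 1$ and $y\in Y$, the bundle
$L_q=O(q)\otimes B$, with the metric given by $F$ on $O(1)$, has a section of
$L^2$ norm 1 whose norm at $y$ is at least $c$. The mean value inequality and
the continuity of $F$ bound the sup norm of any such section by $e^{o(q)}$.
So $L_q$ is basepoint-free, and the Fubini--Study forms $\omega_q$ defined by
the $L^2$ norms satisfy $\omega_q/q\to\omega$, with uniform convergence of
local potentials.

Let $C$ be the intersection of $d-1$ independent random members of $|L_q|$,
chosen with the unitarily invariant measure. Almost surely $C$ is a smooth
connected curve, of genus $g_q$ say, and the expectation of the current $[C]$
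is $\omega_q^{d-1}$. By adjunction and (\ref{numbers}),
$$2g_q-2=(K_Y+(d-1)L_q)L_q^{d-1}=O(q^{d-1}),\qquad \xi\cdot C=O(q^{d-2}).$$
For $q$ large, the image of $C$ in $X$ is a curve which meets $U$. So some
$f\in\B$ is nonconstant on the universal cover of $C$, and $g_q\geq 2$. Choose
a universal covering map $z:\Delta\to C$ at random, using Haar measure on the
unit tangent bundle of $C$. This defines an invariant probability measure
$P_q$ on holomorphic maps $z:\Delta\to Y$. For a continuous $(1,1)$-form
$\beta$ on $Y$, or for $\beta=\omega$, we have
\begin{equation}
\label{average}
\int\Big(\int_{|t|<R}z^*\beta\Big)\,dP_q(z)
=\frac{c_R}{2g_q-2}\int_Y\beta\wedge\omega_q^{d-1},
\end{equation}
where $c_R>0$ depends only on $R<1$.

Let $\chi\geq 0$ be a continuous function on $Y$ with compact support over
$U$. Any disc $x$ in $X$ satisfies $F(x'(t))\leq (1-|t|^2)^{-1}$ at points of
$U$, by the Schwarz lemma. So $z^*(\chi A)$ is at most a fixed multiple of the
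Poincar\'e form. We can choose $\chi$ with
$\int\chi A\wedge\omega^{d-1}>0$, by (\ref{numbers}). Then (\ref{average})
shows that $q^{d-1}/(2g_q-2)$ is bounded. Pass to a subsequence along which
this ratio has a limit, necessarily positive. For each $R$, the expected area
of $z$ on $\{|t|<R\}$ for a K\"ahler metric on $Y$ is then bounded, while its
expected $\omega$-area tends to zero.

Give the space of holomorphic discs in $Y$ the topology of convergence in
measure; it has the same Borel sets as the compact-open topology. A sequence
of discs with locally bounded area has a subsequence which converges to a
holomorphic disc, locally uniformly outside a discrete set (Gromov
compactness). So bounds on the areas over an exhaustion of $\Delta$ define a
compact set, and the measures $P_q$ are tight. On each such compact set,
$\int_{|t|<R}z^*\omega$ is lower semicontinuous, and the bounded function
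$\int_{|t|<R}z^*(\chi A)$ is continuous, by dominated convergence. Hence a
limit $P_\infty$ of the $P_q$ is an invariant probability measure, carried by
discs with $z^*\omega=0$, and
$$\int\chi(z(0))\,|x'(0)|_A^2\,dP_\infty=c'\int_Y\chi\,\omega^{d-1}\wedge A$$
for all $\chi$ as above, with a constant $c'>0$. The event that $x(0)\in U$
and $x'(0)\neq 0$ therefore has positive probability. Up to a null set, it is
the invariant event that $x$ is nonconstant and meets $U$. After we condition
on it, the law of $z(0)$ is absolutely continuous with respect to
$\omega^{d-1}\wedge A$.

Since $z^*\omega=0$, the disc $z$ lifts to a flat disc in $M$ with $F=1$,
unique up to a constant of modulus 1. Multiply the lift by a uniformly random
complex number of modulus between 1 and 2. In a local trivialization of
$M\to Y$, the measure $\mu$ is a constant times $F^d$ times the product of
$\omega^{d-1}\wedge A$ with Haar measure on $\C^*$. (For smooth $F$, expand
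$dd^cF=F(dd^c\log F+d\log F\wedge d^c\log F)$; the general case follows by
approximation.) So the resulting measure has the required properties.
\end{proof}

\section{The graph of the subdifferential}
\label{graphsect}

Write $G_f(v)=df(v)$, viewed locally as a holomorphic function on $M$. Define
$$\Lambda=\{(v,(dG_f)_v): f\text{ is extremal at }v\}\subset T^*M,$$
with projection $\pi:\Lambda\to M$. The function $F=\max\Re G_f$ is a maximum
over a family which is compact in $C^2$ locally. So $F$ is semiconvex. Since
$\B$ is convex, taking real parts identifies the fiber $\Lambda_v$ with the
subdifferential of $F$ at $v$, a compact convex set.

On a small coordinate ball $O\subset M$, choose $C$ so that $F(v)+C|v|^2$
extends to a function $g$ on $\C^m=\R^{2m}$ with $g-|v|^2$ convex. The Legendre
transform $\psi$ of $g$ has Lipschitz gradient. The map
$$(v,\zeta)\longmapsto w=\Re\zeta+2C\langle v,\cdot\,\rangle$$
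is a bijection from $\pi^{-1}(O)$ to the open set $(\nabla\psi)^{-1}(O)$.
Its inverse $\Phi$ is determined by $v=\nabla\psi(w)$, and so is
bi-Lipschitz. Thus $\Lambda$ is a Lipschitz manifold of real dimension $2m$,
with a Lebesgue measure class $\lambda$.

At almost every point, $\Phi$ is differentiable. There $\Lambda$ has a tangent
space $N$, and all short secants from that point make a small angle with $N$.
The space $N$ is Lagrangian for $\Re\sigma$, where $\sigma$ is the holomorphic
symplectic form on $T^*M$, because the Hessian of $\psi$ is symmetric. It
follows that $N\cap iN$ is $\sigma$-orthogonal to $N$. Call a point of
differentiability {\it regular} if $\dim_{\C}(N\cap iN)\leq 1$.

A {\it leaf} is a holomorphic disc $c=dG_f\circ v:\Delta\to\Lambda$, where $v$
is a flat disc in $M$ with $1\leq F\circ v\leq 2$, the projection $x$ is
nonconstant and meets $U$, and $f$ is extremal along $v$. We say that $f$
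{\it represents} $c$.

\begin{theorem}
\label{leaves}
There is an $\Aut(\Delta)$-invariant probability measure $P$ on leaves such
that $c(0)$ is almost surely regular, and the law of $c(0)$ is absolutely
continuous with respect to $\lambda$.
\end{theorem}

We use a theorem of Caravenna and Daneri \cite[Theorem 3.3]{CD}: for a
differentiable convex function $\psi$ on a Euclidean space, the conditional
measures of Lebesgue measure on the fibers of $\nabla\psi$ are equivalent to
Lebesgue measure on those convex sets, each in its own dimension. So the
conditional measures of $\lambda$ for the map $\pi$ are equivalent to Lebesgue
measure on the fibers $\Lambda_v$.

\begin{lemma}
\label{regular}
The measure $\mu$ is absolutely continuous with respect to $\pi_*\lambda$.
For $\mu$-almost every $v$, almost every point of $\Lambda_v$ is regular.
\end{lemma}

\begin{proof}
If $F$ is smooth, then $\sigma$ restricts on the graph $\Lambda$ to a constant
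multiple of $dd^cF$. So, up to a constant factor, $\mu$ is the pushforward of
the measure $\Phi^*(\sigma^{m-1}\wedge A)$. This remains true in general.
Indeed, when we mollify $g$, the corresponding maps $\Phi$ are uniformly
Lipschitz and converge locally uniformly, so that the pullbacks of a smooth
form converge weakly. The form $\sigma^{m-1}\wedge A$ vanishes on $N$ unless
the point is regular. Hence $\mu$ is absolutely continuous with respect to
$\pi_*\lambda$, and for $\mu$-almost every $v$ the regular points have positive
measure in $\Lambda_v$. Also, almost all points of $\Lambda_v$ are points of
differentiability. It remains to see that $\dim(N\cap iN)$ takes the same value
at all points of differentiability in the relative interior of $\Lambda_v$.

For $\zeta\in\Lambda_v$ and $J\in\C^m$, put
$$b_\zeta(J)=\liminf_{s\downarrow 0,\ J'\to J}
\frac{F(v+sJ')-F(v)-s\Re\zeta(J')}{s^2}.$$
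Then $b_\zeta\geq\Re Q$, where $Q$ is the quadratic Taylor term of a function
$G_f$ giving $\zeta$. So $b_\zeta(J)+b_\zeta(iJ)\geq 0$. Let $Z_\zeta$ be the
set where this sum is zero, and $D_\zeta$ the set where $b_\zeta$ is finite.
The function $b_\zeta(J)$ is concave in $\zeta$. It follows that $D_\zeta$ and
$Z_\zeta$ do not depend on $\zeta$ in the relative interior of $\Lambda_v$.

At a point of differentiability, the second-order difference quotients of
$\psi$ converge to a quadratic form. The Legendre transform is continuous for
epi-convergence \cite[Theorem 11.34]{RW}, and so $b_\zeta+C|\cdot|^2$ is the
Legendre transform of that form. Thus $D_\zeta$ is a real subspace, $b_\zeta$
is a quadratic form on it, and
$$N=\{(J,\alpha): J\in D_\zeta,\ \Re\alpha|_{D_\zeta}=(db_\zeta)_J\}.$$
If $(J,\alpha)\in N\cap iN$, then $2b_\zeta(J)=\Re\alpha(J)=-2b_\zeta(iJ)$,
and so $J\in Z_\zeta$. Conversely, if $J\in Z_\zeta$, then $J$ and $iJ$ lie in
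the kernel of the nonnegative form $b_\zeta-\Re Q$ on $D_\zeta$, and so
$(J,dQ_J)\in N\cap iN$. Finally, $(0,\alpha)$ is in $N\cap iN$ exactly when
$\alpha$ vanishes on $D_\zeta$. So $\dim(N\cap iN)$ depends only on $D_\zeta$
and $Z_\zeta$.
\end{proof}

\begin{proof} (Theorem \ref{leaves})
Let $v$ be a random flat disc as in Theorem \ref{discs}. The leaves over $v$
form a compact convex set $\mathcal{Z}(v)$ of holomorphic sections of
$v^*T^*M$. Evaluation at $t$ maps it onto $\Lambda_{v(t)}$, by Lemma
\ref{hardy}. Let $W$ be the real vector space spanned by differences of its
elements.

For almost every $t$, we have $x'(t)\neq 0$ and the relative interior of
$\Lambda_{v(t)}$ has a regular point. At that point, $N\cap iN$ is the tangent
line of a leaf over $v$, which is not vertical for $\pi$. Since $N$ contains
the vertical space $W(t)$ of values at $t$, that space is totally real. Take a
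maximal family $w_1,\ldots,w_k$ in $W$ which is linearly independent over the
meromorphic functions on $\Delta$. Any $w\in W$ is $\sum a_iw_i$ with $a_i$
meromorphic. The $a_i$ are real almost everywhere, hence constant. So $W$ is
finite-dimensional, and evaluation at $t$ is injective on $W$ for $t$ outside
a discrete set.

Now choose $c$ in $\mathcal{Z}(v)$ according to normalized Lebesgue measure.
This rule commutes with $\Aut(\Delta)$. Almost surely, evaluation at 0 is an
affine isomorphism from $\mathcal{Z}(v)$ to $\Lambda_{v(0)}$. So $c(0)$ is
uniformly distributed in $\Lambda_{v(0)}$, given $v$. Lemma \ref{regular} and
the theorem of Caravenna and Daneri complete the proof.
\end{proof}

\section{Nearby leaves}
\label{nearsect}

The next result replaces differentiability of the holonomy.

\begin{theorem}
\label{holder}
For $P$-almost every leaf $c$, the following holds. Let $c_j$ be leaves
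converging locally uniformly to $c$, with $\dist(c_j(0),c(0))\leq\delta_j$ and
$0<\delta_j\to 0$. Let $t_1\in\Delta$, and let $(\tau,y)\in\C\times\C^{2m-1}$
be holomorphic coordinates on $T^*M$ near $c(t_1)$ with
$(\tau\circ c)'(t_1)\neq 0$. Write $c$ and $c_j$ near $t_1$ as the graphs of
functions $y(\tau)$ and $y_j(\tau)$. Then, on a fixed neighborhood of
$\tau(c(t_1))$, we have $|y_j-y|\leq\delta_j^{1-\epsilon}$ for every
$\epsilon>0$ and all large $j$.
\end{theorem}

The reason is that the difference of two leaves takes most of its values near
a totally real subspace. We need two lemmas on such functions. For the
compactness properties of subharmonic functions used below, including Hartogs's
lemma and convergence of gradients in $L^1_{\rm loc}$, see
\cite[section 3.2]{Hormander}.

\begin{lemma}
\label{rotation}
Let $N_t\subset\C^k$ be a measurable family of totally real subspaces, for
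$t\in\Delta$. Let $d_j:\Delta\to\C^k$ be nonzero holomorphic maps such that
$\dist(d_j(t),N_t)/|d_j(t)|$ tends to zero in measure. If $a_j\to\infty$ and
$a_j^{-1}\log|d_j|$ converges in $L^1_{\rm loc}$ to a subharmonic function $u$,
then $u$ is constant.
\end{lemma}

\begin{proof}
There is a countable set of complex quadratic forms $Q$ such that every
totally real subspace has $\Re Q\geq 2|\cdot|^2$ on it for one of them. Fix
$Q$, and suppose that the set $T$ of $t$ for which this holds on $N_t$ has
positive measure. It is enough to show that $\nabla u=0$ almost everywhere
on $T$.

Put $h_j=Q(d_j)$. On $T$, outside a set of measure tending to zero, we have
$\Re h_j\geq|d_j|^2\geq c|h_j|$ for a constant $c>0$. After passing to a
subsequence, the functions $u_j=(2a_j)^{-1}\log|h_j|$ and their gradients
converge in $L^1_{\rm loc}$. The limit $u_\infty$ agrees with $u$ almost
everywhere on $T$, and hence so do their gradients. We can also assume that
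$g_j=h_j/|h_j|$ has a weak-$*$ limit $g$ in $L^\infty$. Then $\Re g\geq c$ on
$T$. Now
$$g_j\,\overline{\partial}u_j=-(2a_j)^{-1}\,\overline{\partial}g_j,$$
and the right side tends to zero as a distribution. So
$g\,\overline{\partial}u_\infty=0$, which proves the lemma.
\end{proof}

\begin{lemma}
\label{scales}
Let $N\subset\C^k$ be totally real and let $0<\epsilon<1$. There is a
$\theta>0$ with the following property. Let $d:\Delta\to\C^k$ be holomorphic
with $|d|\leq 1$. Suppose that, for every $\rho\leq 1$, the inequality
$\dist(d(t),N)\leq\theta|d(t)|$ holds on the disc $|t|<\rho$ outside a set of
area at most $\theta\rho^2$. Then
$$\sup_{|t|\leq 1/2}|d(t)|\leq (e|d(0)|)^{1-\epsilon}.$$
\end{lemma}

\begin{proof}
Assume that $d\neq 0$, and put $L(\rho)=\log\sup_{|t|<\rho}|d(t)|$. We claim
that, for $\theta$ small enough,
\begin{equation}
\label{alternative}
L(\tfrac12)-L(\tfrac14)\leq\epsilon\,(L(1)-L(\tfrac12))
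\qquad\text{or}\qquad L(\tfrac12)\leq\log|d(0)|+1.
\end{equation}
Suppose not. Take counterexamples $d_j$ with $\theta\to 0$, multiply them by
positive constants so that $L(\frac12)=0$, and let $a_j=-L(\frac14)$. Then
$L(1)\leq a_j/\epsilon$. If the $a_j$ are bounded, a subsequence of the $d_j$
converges to a holomorphic map with values in $N$. It is a constant of norm 1,
and so the second alternative holds for $j$ large. If $a_j\to\infty$, a
subsequence of $a_j^{-1}\log|d_j|$ converges in $L^1_{\rm loc}$. The limit is a
constant by Lemma \ref{rotation}, and it is at most $-1$. By Hartogs's lemma,
that contradicts $L(\frac12)=0$. This proves the claim.

Apply (\ref{alternative}) to $d(2^{-i}t)$ for $i=0,1,\ldots$, stopping when the
second alternative holds, if it ever does. Summing a geometric series gives
$$L(\tfrac12)\leq\log|d(0)|+1+\frac{\epsilon}{1-\epsilon}(L(1)-L(\tfrac12)).$$
Since $L(1)\leq 0$, the lemma follows.
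\end{proof}

\begin{proof} (Theorem \ref{holder})
Cover the connected set $\{t: c'(t)\neq 0\}$ by countably many small discs, on
each of which there are coordinates with $c(t)=(t,0)$. There $c_j$ is the graph
of a holomorphic map $d_j\to 0$, for $j$ large. The number $|d_j(t)|$ is
comparable to the distance from $c(t)$ to this piece of $c_j$. So a change of
coordinates alters it by a bounded factor, and the same holds for the
coordinates in the theorem. For almost every $t$, the point $c(t)$ is regular,
with tangent space $\C\times N_t$ for a totally real $N_t$. Since $(0,d_j(t))$
is a secant of $\Lambda$, its angle with $N_t$ tends to zero.

By the Lebesgue density theorem, almost every $t_0$ has the following property.
For every $\theta>0$ there is an $l>0$ such that $t_0$ is a density point of
the set of $t$ for which all secants of $\Lambda$ from $c(t)$ of length at most
$l$ make an angle at most $\theta$ with the tangent space at $c(t_0)$. By
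invariance of $P$, we can assume that $t_0=0$ has this property. Given
$\epsilon$, Lemma \ref{scales} then applies to $d_j$ on a fixed small disc
around 0, for all large $j$. Also, $|d_j(0)|=O(\delta_j)$. So
$|d_j|=O(\delta_j^{1-\epsilon})$ on a neighborhood of 0, which may depend on
$\epsilon$.

Consider the subharmonic functions $u_j=\log|d_j|/\log(1/\delta_j)$, which are
negative for $j$ large. Any subsequence has a further subsequence which, on
each of our discs, tends to $-\infty$ locally uniformly or converges in
$L^1_{\rm loc}$. By Lemma \ref{rotation}, the limit on each disc is a constant
in $[-\infty,0]$. These constants agree on overlaps, and they are at most $-1$
by the previous paragraph. Hartogs's lemma gives the theorem.
\end{proof}

\section{Entropy}
\label{entropysect}

We now finish the proof of Theorem \ref{bundle}. Restricting covectors to the
fibers of $M\to X'$ gives a holomorphic map $T^*M\to E$. It sends a leaf $c$,
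represented by $f$, to the curve $\gamma=(x,\eta)$, where $\eta(t)$ is the value
of $df$ at $x(t)$. Over $U$ this is a curve in $T^*X$. In local coordinates on
$U$, define the bilinear form
$$\beta((x_1,\eta_1),(x_2,\eta_2))=\eta_1(x_2)-\eta_2(x_1).$$
Let $\hat c$ be a nearby leaf, represented by $\hat f$. Choose a local parameter
on each of the two leaves, and denote derivatives by dots. Then
\begin{equation}
\label{slope}
(\hat f\circ x)^{\textstyle\cdot}=\beta(\hat\gamma-\gamma,\dot\gamma)
+O\big(|\hat\gamma-\gamma|\,(|\hat\gamma-\gamma|
+|\dot{\hat\gamma}-\dot\gamma|)\big),
\end{equation}
uniformly while $\gamma$ and $\dot\gamma$ stay in a compact set. To see this,
expand $d\hat f$ around $\hat x$ and apply it to $\dot x$. Then use that the
Hessian of $\hat f$ is symmetric and takes $\dot{\hat x}$ to $\dot{\hat\eta}$,
and that $\eta(\dot x)=0$ by Lemma \ref{hardy}.

Fix a metric on the space of leaves which defines locally uniform convergence
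and is invariant under rotations of $\Delta$.

\begin{lemma}
\label{coupling}
There is a constant $0<\kappa<1$, and for each small $\delta>0$ a random triple
$(c,\hat c,h)$, with the following properties. The leaves $c$ and $\hat c$ both
have law $P$, and $h$ is a holomorphic function on $\Delta$ with
$\|h\|\leq\delta$. The law of the triple is invariant under rotations of
$\Delta$. With probability at least $\kappa$, the triple is {\rm successful},
meaning that:

(i) $\dist(c(0),\hat c(0))\leq\delta$, and $\dist(c,\hat c)$ is at most a
nonrandom quantity which tends to zero with $\delta$;

(ii) $h=\hat f\circ x$ for some $\hat f$ representing $\hat c$, and
$|h'(0)|\geq\kappa\delta$.
\end{lemma}

\begin{proof}
Almost surely, $c(0)$ is regular and lies over $U$, and $\dot x(0)\neq 0$. Take
canonical coordinates $(x,u;\alpha,\eta)$ on $T^*M$, where $x\in X'$ and
$u\in T_xX$, so that $\sigma=d\alpha\wedge dx+d\eta\wedge du$. Consider the
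complex linear form
$$k=\beta(d\gamma,\dot\gamma(0))=d\eta(\dot x(0))-\dot\eta(0)(dx)$$
on the tangent space of $T^*M$ at $c(0)$. We claim that $k$ is nonzero on $N$.
We have $N\cap iN=\C\,\dot c(0)$, so that $N+iN$ is the hyperplane
$\sigma$-orthogonal to $\dot c(0)$. If $k$ vanished on $N$, it would be a
multiple of $\sigma(\cdot,\dot c(0))$. But the latter form has the nonzero term
$d\alpha(\dot x(0))$, whereas $k$ is nonzero and does not involve $d\alpha$.
This proves the claim.

Hence there are a chart $\Phi$ of $\Lambda$ as in section \ref{graphsect}, a
coordinate vector $e\in\R^{2m}$, and a compact set $\mathcal{A}$ of leaves of
positive probability on which $c(0)=\Phi(w)$ lies over $U$ and
$|k(\partial_e\Phi(w))|$ has a positive lower bound. Divide $\mathcal{A}$ into
finitely many Borel pieces of small diameter. On each piece, the law of $w$ has
a density $\rho\in L^1$, by Theorem \ref{leaves}. Choose a piece and a point $w$
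with density $\min(\rho(w),\rho(w+\delta e))$. Then choose $c$ and $\hat c$ in
that piece, with the conditional laws given $c(0)=\Phi(w)$ and
$\hat c(0)=\Phi(w+\delta e)$. This defines a measure on pairs whose two
marginals are at most $P$. Its mass tends to $P(\mathcal{A})$ as $\delta\to 0$,
because translation is continuous in $L^1$. That remains true if the diameters
of the pieces tend to zero slowly enough.

For such a pair, choose representing functions $f$ and $\hat f$ measurably. The
function $\Re(G_f-G_{\hat f})$ is nonpositive at $\hat v(0)$, and its gradient is
$O(\delta)$ on the segment from $v(0)$ to $\hat v(0)$. So
$F(v(0))-\Re d\hat f(v(0))=O(\delta^2)$. By Lemma \ref{hardy}, the function
$h=\hat f\circ x$ has $\|h\|=O(\delta)$. By (\ref{slope}), the difference
$h'(0)/\delta-k(\partial_e\Phi(w))$ tends to zero in probability.

Complete the measure on pairs to any coupling of $P$ with itself, taking $h=0$
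on the added part. Apply a uniformly random rotation to the whole triple. After
rescaling $\delta$ by a constant factor, we have the lemma.
\end{proof}

\begin{proof} (Theorem \ref{bundle})
Fix an integer $b\geq 1000/\kappa$, and then an integer $K$ with
\begin{equation}
\label{K}
K\kappa/2>40\,m\log b.
\end{equation}
Let $a_s(t)=(t+\tanh s)/(1+t\tanh s)$, a one-parameter subgroup of
$\Aut(\Delta)$. For $\mathbf{s}=(s_1,\ldots,s_K)\in\R^K$, let
$p_i(\delta,\mathbf{s})$ be the probability that the triple of Lemma
\ref{coupling} is successful and satisfies
\begin{equation}
\label{quiet}
\sup_{|t|\leq 1/2}|(h\circ a_{s_j-s_i})'(t)|\leq\frac{\delta}{bK}
\qquad\text{for all }j\neq i.
\end{equation}

The mean value inequality bounds the square of
$\sup_{|t|\leq 1/2}|(h\circ e^{i\varphi}a_s)'(t)|$ by a constant times the
integral of $|h'|^2$ over the disc $e^{i\varphi}a_s(\{|t|\leq 3/4\})$. The set
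of $(s,\varphi)$ for which that disc contains a given point $t$ has measure
$O(1-|t|^2)$. Also, $\int_\Delta|h'|^2(1-|t|^2)\leq\pi\|h\|^2$. So
$$\int_{\R}\int_0^{2\pi}\sup_{|t|\leq 1/2}
|(h\circ e^{i\varphi}a_s)'(t)|^2\,d\varphi\,ds\leq C\|h\|^2$$
for an absolute constant $C$. By rotation invariance and Chebyshev's inequality,
the average of $p_i(\delta,\mathbf{s})$ over $\mathbf{s}\in[0,R]^K$ is at least
$\kappa-Cb^2K^3/R$. Choose $R$ so that this is at least $\kappa/2$.

Put $\delta_l=b^{-l}/100$. We will prove that, for every $\mathbf{s}$,
\begin{equation}
\label{goal}
\limsup_{q\to\infty}\ \frac1q\sum_{l=2q}^{3q-1}\sum_{i=1}^K
p_i(\delta_l,\mathbf{s})\leq 40\,m\log b.
\end{equation}
Averaging over $[0,R]^K$ and applying Fatou's lemma then contradicts (\ref{K}).
So fix $\mathbf{s}$, and fix $\theta>0$.

{\it Transversals.} For almost every leaf $c_0$ and each $i$, there are
coordinates on $U$ near $x_0(a_{s_i}(0))$ whose first coordinate $\tau$
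satisfies $\tau(x_0(a_{s_i}(t)))=t$ near 0. For all $c$ in a small neighborhood
of $c_0$, the function $\tau\circ x\circ a_{s_i}$ has a unique zero $t_i$ near 0.
We can arrange that $|t_i|\leq\kappa/100$ and that the derivative at $t_i$ has
modulus between $1/2$ and $2$. Let $\gamma_i(c)$ and $\dot\gamma_i(c)$ be the
value and the $\tau$-derivative of $\gamma$ at this point of the leaf.

Countably many such neighborhoods cover almost all leaves. Apply Theorem
\ref{holder} to the leaves $c\circ a_{s_i}$, together with Cauchy's estimate.
By inner regularity of $P$, we obtain finitely many disjoint compact sets
$\mathcal{K}_\nu$ of leaves, of total probability at least $1-\theta$ and each
contained in one of our neighborhoods, with the following property. If $c$ and
$\hat c$ lie in the same $\mathcal{K}_\nu$, and $\delta$ is small enough, then
\begin{equation}
\label{close}
\begin{gathered}
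\dist\big(c(a_{s_i}(0)),\hat c(a_{s_i}(0))\big)\leq\delta
\quad\text{for some }i\quad\text{implies}\\
|\gamma_j(\hat c)-\gamma_j(c)|+|\dot\gamma_j(\hat c)-\dot\gamma_j(c)|
\leq\delta^{3/4}\quad\text{for all }j.
\end{gathered}
\end{equation}

{\it Discretization.} Let $r=b^{-q}$. Take a cubical grid of mesh $r$ in
$\C^{2n}$, and nested square grids of mesh $b^{-l}$, $l\geq 0$, in $\C$.
Translate the first grid by a uniformly random vector, and all the others by one
independent vector which is uniform in the unit square. For $c$ in one of the
sets $\mathcal{K}_\nu$, let $V_i(c)$ be the center of the cube containing
$\dot\gamma_i(c)$, and put
$$S_i(c)=\beta(\gamma_i(c),V_i(c)).$$
Let $V=(\nu,V_1,\ldots,V_K)$, let $S_i^l$ be the square of mesh $b^{-l}$
containing $S_i$, and let $S^l=(S_1^l,\ldots,S_K^l)$. Outside the sets
$\mathcal{K}_\nu$, give all these variables one dummy value. For fixed
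translations, they are random variables on the space of leaves with finitely
many values. We write $H$ for Shannon entropy.

{\it The upper bound.} The compact set $\Lambda\cap\{1\leq F\leq 2\}$ is covered
by $O(r^{-10m})$ sets of diameter $r^5$. If we know $\nu$ and which of these sets
contains $c(a_{s_1}(0))$, then (\ref{close}) determines all $\gamma_j$ and
$\dot\gamma_j$ to within $r^{15/4}$. That leaves a bounded number of
possibilities for $(V,S^{3q})$. So, uniformly in the translations,
\begin{equation}
\label{upper}
\sum_{l=2q}^{3q-1}H(S^{l+1}\mid S^l,V)\leq H(S^{3q}\mid V)
\leq 10\,mq\log b+O(1).
\end{equation}
The point is that the coefficient of $q$ does not involve $K$.

{\it The lower bound.} Fix $l$ with $2q\leq l<3q$, and let $\delta=\delta_l$.
Let $W_i$ consist of $V$, $S_i^l$, and the $S_j^{l+1}$ for $j\neq i$. By the
chain rule, and since conditioning decreases entropy,
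\begin{equation}
\label{chain}
H(S^{l+1}\mid S^l,V)\geq\sum_{i=1}^K H(S_i^{l+1}\mid W_i).
\end{equation}
We use the following elementary inequality. If two pairs $(T,W)$ and
$(\hat T,\hat W)$ of finitely valued random variables have the same law, then
\begin{equation}
\label{guess}
H(T\mid W)\geq\tfrac12\operatorname{Prob}(W=\hat W,\ T\neq\hat T).
\end{equation}
Indeed, let $T_0(W)$ be the most likely value of $T$ given $W$. Since
$-\log p\geq 1-p$, the left side is at least the probability that
$T\neq T_0(W)$. The event on the right implies that $T\neq T_0(W)$ or
$\hat T\neq T_0(\hat W)$.

Take the two leaves of Lemma \ref{coupling} and compose them with $a_{-s_i}$.
Call the results $c$ and $\hat c$; each still has law $P$. With probability at
least $p_i(\delta,\mathbf{s})-2\theta$, the triple is successful, (\ref{quiet})
holds, and both leaves lie in the union of the $\mathcal{K}_\nu$. Consider such
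an outcome, with $q$ large. Then the two leaves lie in the same
$\mathcal{K}_\nu$, and (\ref{close}) applies. Since $\delta^{3/4}\leq r^{3/2}$,
we have $V(c)=V(\hat c)$ except for a proportion $O(r^{1/2})$ of the
translations. When $V(c)=V(\hat c)$, formula (\ref{slope}) gives
$$S_j(\hat c)-S_j(c)=\frac{d(h\circ a_{s_j-s_i})}{d\tau}\Big|_{t=t_j}
+O(r\delta^{3/4}+\delta^{3/2}).$$
The error is $o(\delta)$, because $\delta\geq r^3/100$. The bounds
$\|h\|\leq\delta$ and $|t_i|\leq\kappa/100$ imply that
$|h'(t_i)-h'(0)|\leq\kappa\delta/10$. Therefore
$$\frac{\kappa\delta}{4}\leq|S_i(\hat c)-S_i(c)|\leq 4\delta,\qquad
|S_j(\hat c)-S_j(c)|\leq\frac{3\delta}{bK}\quad(j\neq i).$$
By the choice of $b$, the lower bound forces
$S_i^{l+1}(\hat c)\neq S_i^{l+1}(c)$. A random square grid of mesh $\rho$
separates two points at distance $D$ with probability at most $2D/\rho$. So the
upper bounds show that $W_i(\hat c)=W_i(c)$ for a proportion at least
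$1-0.08-0.06-o(1)>1/2$ of the translations. By (\ref{guess}), the average of
$H(S_i^{l+1}\mid W_i)$ over the translations is at least
$(p_i(\delta_l,\mathbf{s})-2\theta)/4$.

Together with (\ref{upper}) and (\ref{chain}), this bounds the left side of
(\ref{goal}) by $40m\log b+2K\theta$. As $\theta$ was arbitrary, (\ref{goal})
holds. This contradiction shows that $E$ is big.
\end{proof}

\section{Bounded functions of smaller rank}

Let $\X$ be the universal cover of a smooth projective $n$-fold $X$, and let
$H^\infty$ be its algebra of bounded holomorphic functions. Let $s$ be the rank
of the sheaf $E\subset\Omega^1_X$ generated by their differentials. Thus $E$
defines a foliation of codimension $s$, possibly singular.

\begin{theorem}
\label{dichotomy}
If $s>0$, then at least one of the following holds.

(i) The leaves of this foliation are algebraic, and $X$ has $2s$ algebraically
independent symmetric differentials.

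(ii) There is a finite-dimensional real representation of $\pi_1X$ with infinite
image.
\end{theorem}

This implies Theorem \ref{main}(a). Indeed, Brunebarbe, Klingler and Totaro
proved that a compact K\"ahler manifold has a nonzero symmetric differential as
soon as its fundamental group has an infinite linear quotient
\cite[Theorem 0.1]{BKT}.

\begin{proof}
As in section \ref{bundlesect}, we can assume that $E$ is locally free. Let $\B$
be the unit ball of $H^\infty$ and $F$ the associated norm on $E^*$. Let
$U\subset X$ be the Zariski open set where $E$ is a subbundle of $\Omega^1_X$.
Its inverse image $\widetilde U\subset\X$ is connected.

We first construct a manifold on which $H^\infty$ gives local coordinates. Near
a point of $\widetilde U$, choose $f_1,\ldots,f_s\in H^\infty$ with independent
differentials. On a neighborhood independent of $f$, every $f\in H^\infty$ can
be written as $\varphi_f(f_1,\ldots,f_s)$, with $\varphi_f$ holomorphic on a
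fixed ball. Given two points of $\widetilde U$, we can use the same $f_i$ at
both. Call the points equivalent if the $f_i$ have the same values there and the
germs $\varphi_f$ agree for all $f$. This does not depend on the choice of the
$f_i$. By the identity theorem, the equivalence relation is closed and the
quotient map is open. So the quotient is a complex manifold $\M$ of dimension
$s$, with charts $(f_1,\ldots,f_s)$, and $p:\widetilde U\to\M$ is a
$\pi_1X$-equivariant submersion. We have $E^*=p^*T\M$ on $\widetilde U$.

By the Riemann extension theorem, $H^\infty$ is exactly the algebra of bounded
holomorphic functions on $\M$. These functions give local coordinates
everywhere, and so $\M$ is Kobayashi hyperbolic. Hence $\Aut(\M)$ is a real Lie
group acting properly on $\M$ \cite[section 5.4]{Kobayashi}. Let $G$ be the
closure in $\Aut(\M)$ of the image of $\pi_1X$.

Suppose that $G$ has positive dimension. We claim that the adjoint action of
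$\pi_1X$ on the Lie algebra of $G$ has infinite image, which gives (ii). If not,
we can replace $X$ by a finite \'etale covering and assume that the action is
trivial. Then $\M$ has a nonzero $\pi_1X$-invariant holomorphic vector field
$\vartheta$ whose flow $\phi_t$ is defined for all real $t$. It gives a section
of $E^*$ over $U$. For $f\in H^\infty$ and a smooth compactly supported function
$\chi$ on $\R$, both
$$f_\chi=\int\chi(t)\,f\circ\phi_t\,dt\qquad\text{and}\qquad
df_\chi(\vartheta)=-\int\chi'(t)\,f\circ\phi_t\,dt$$
belong to $H^\infty$. As $\chi$ runs through an approximate identity, $f_\chi$
tends to $f$ locally uniformly on $\X$, by Montel's theorem. So near every point
of $\X$, the bundle $E$ has a frame consisting of forms $df_\chi$. It follows that
$\vartheta$ extends to a holomorphic section of $E^*$ over $X$. The
plurisubharmonic function $F(\vartheta)$ on $X$ must be a positive constant. Take
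a small disc $x$ in $\widetilde U$ such that $p\circ x$ is an immersed integral
curve of $\vartheta$, up to scaling. Then $\vartheta\circ x$ is a flat disc. By
Lemma \ref{hardy}, an extremal function $f$ has $f\circ x=0$. This contradicts
$df(\vartheta)=F(\vartheta)>0$, and the claim is proved.

It remains to treat the case where $G$ is discrete. Choose a coordinate ball
$O\subset\M$, with coordinates $f_1,\ldots,f_s$, which is disjoint from its
translates by the nontrivial elements of $G$. For $o\in O$, the image $Z_o$ of
$p^{-1}(o)$ in $U$ is a closed analytic subset of pure dimension $n-s$, and a
union of leaves. The $Z_o$ are the fibers of a submersion from an open subset of
$U$ to $O$. The pullback of Euclidean volume on $O$ is a bounded form with respect
to a K\"ahler metric on $X$, by Cauchy's estimate for the $f_i$. So almost every
$Z_o$ has finite volume, by Fubini's theorem. By Bishop's theorem \cite{Bishop},
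the closure of such a $Z_o$ in $X$ is analytic, hence algebraic. Thus the
algebraic leaves fill a set of positive measure. Since the Hilbert scheme has only
countably many components, there is a dominant rational map $X\dashrightarrow T$
to a smooth variety of dimension $s$ whose general fibers are the closures of
leaves.

On a dense Zariski open set, $E^*$ is the pullback of the tangent bundle of $T$.
The norm $F$ descends to that tangent bundle, because the functions in $\B$ are
locally pulled back from $T$ and the general fiber is irreducible. Let
$X_0\subset X$ be a general complete intersection of very ample divisors, of
dimension $s$. It is generically finite over $T$, its inverse image in $\X$ is
connected by the Lefschetz theorem, and $E|_{X_0}\to\Omega^1_{X_0}$ is generically
an isomorphism. Theorem \ref{bundle}, applied to the restrictions of the functions
in $\B$, shows that $E|_{X_0}$ is big. So the ring
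$\bigoplus_i H^0(X_0,S^iE)$ has transcendence degree $2s$.

Let $\alpha\in H^0(X_0,S^iE)$. As a function on $E^*|_{X_0}$, it is bounded by a
constant times $F^i$. A general tangent vector to $T$ has finitely many preimages
in $E^*|_{X_0}$. The $k$th elementary symmetric function of the values of $\alpha$
at these preimages is a rational section of $S^{ik}\Omega^1_T$. Its pullback is a
rational section of $S^{ik}E$ on $X$ which is bounded by a constant times $F^{ik}$,
and so is holomorphic. Thus every $\alpha$ is integral over the image of
$\bigoplus_i H^0(X,S^iE)$. That ring therefore has transcendence degree at least
$2s$, which gives (i).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BK} E.~Bedford and M.~Kalka. Foliations and complex Monge--Amp\`ere
equations. {\it Comm.\ Pure Appl.\ Math.} {\bf 30} (1977), 543--571.

\bibitem{BT} E.~Bedford and B.~A.~Taylor. A new capacity for plurisubharmonic
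functions. {\it Acta Math.} {\bf 149} (1982), 1--40.

\bibitem{Bishop} E.~Bishop. Conditions for the analyticity of certain sets.
{\it Michigan Math.\ J.} {\bf 11} (1964), 289--304.

\bibitem{BD} S.~Boucksom and S.~Diverio. A note on Lang's conjecture for
quotients of bounded domains. {\it \'Epijournal G\'eom.\ Alg\'ebrique} {\bf 5}
(2021), Article 5.

\bibitem{BKT} Y.~Brunebarbe, B.~Klingler, and B.~Totaro. Symmetric differentials
and the fundamental group. {\it Duke Math.\ J.} {\bf 162} (2013), 2797--2813.

\bibitem{CDG} B.~Cadorel, S.~Diverio, and H.~Guenancia. On subvarieties of
singular quotients of bounded domains. arXiv:1905.04212.

\bibitem{CD} L.~Caravenna and S.~Daneri. The disintegration of the Lebesgue
measure on the faces of a convex function. {\it J.\ Funct.\ Anal.} {\bf 258}
(2010), 3604--3661.

\bibitem{Demailly} J.-P.~Demailly. {\it Analytic methods in algebraic geometry.}
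International Press (2012).

\bibitem{deThelin} H.~de Th\'elin. Sur la laminarit\'e de certains courants.
{\it Ann.\ Sci.\ \'Ecole Norm.\ Sup.} {\bf 37} (2004), 304--311.

\bibitem{Dinh} T.-C.~Dinh. Suites d'applications m\'eromorphes multivalu\'ees et
courants laminaires. {\it J.\ Geom.\ Anal.} {\bf 15} (2005), 207--227.

\bibitem{Fu} J.~H.~G.~Fu. Monge--Amp\`ere functions I. {\it Indiana Univ.\ Math.\
J.} {\bf 38} (1989), 745--771.

\bibitem{Guth} L.~Guth. A short proof of the multilinear Kakeya inequality.
{\it Math.\ Proc.\ Cambridge Philos.\ Soc.} {\bf 158} (2015), 147--153.

\bibitem{Hormander} L.~H\"ormander. {\it Notions of convexity.} Birkh\"auser
(1994).

\bibitem{Kikuta} S.~Kikuta. Carath\'eodory measure hyperbolicity and positivity
of canonical bundles. {\it Proc.\ Amer.\ Math.\ Soc.} {\bf 139} (2011),
1411--1420.

\bibitem{Kobayashi} S.~Kobayashi. {\it Hyperbolic complex spaces.} Springer
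(1998).

\bibitem{Kratz} H.~Kratz. Compact complex manifolds with numerically effective
cotangent bundles. {\it Doc.\ Math.} {\bf 2} (1997), 183--193.

\bibitem{Lazarsfeld} R.~Lazarsfeld. {\it Positivity in algebraic geometry II.}
Springer (2004).

\bibitem{LZ} V.~Lin and M.~Zaidenberg. Liouville and Carath\'eodory coverings in
Riemannian and complex geometry. arXiv:alg-geom/9611020.

\bibitem{Minty} G.~Minty. Monotone (nonlinear) operators in Hilbert space.
{\it Duke Math.\ J.} {\bf 29} (1962), 341--346.

\bibitem{Mok} N.~Mok. Extremal bounded holomorphic functions and an embedding
theorem for arithmetic varieties of rank $\geq 2$. {\it Invent.\ Math.}
{\bf 158} (2004), 1--31.

\bibitem{RW} R.~T.~Rockafellar and R.~Wets. {\it Variational analysis.} Springer
(1998).

\end{thebibliography}
\end{document}
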